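\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\Ksep}{K^{\mathrm{sep}}}
\newcommand{\hh}{\hat h}
\newcommand{\dl}{\delta^{\log}}
\newcommand{\good}{\mathrm{good}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Eventual Stability in Every Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

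\begin{abstract}
We prove the eventual stability conjecture of Jones and Levy for every rational function over a finitely generated field of characteristic $p$ that is not post-critically finite. There is no restriction on $p$, and the function may be wildly ramified or inseparable. The proof compares upper and lower bounds for the ramification of the fields generated by a backward orbit. Wild ramification is bounded by cross ratios of conjugate points, which we estimate with the Hodge index theorem. As applications, we prove an analog of Sookdeo's conjecture on integral points in backward orbits and an unconditional finite index theorem for arboreal representations, which applies to quadratic rational functions in characteristic $2$.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

Let $K$ be a field, let $f\in K(z)$ have degree $d\ge2$, and let $\beta\in\bP^1(K)$. The pair $(f,\beta)$ is {\bf eventually stable} if the number of irreducible factors over $K$ of the equation $f^n(z)=\beta$, counted with multiplicity, is bounded independently of $n$. Jones and Levy made the following conjecture.

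\begin{conj}\cite[Conjecture 1.2(2)]{JL}\label{conj}
If $K$ is a function field, $\beta$ is not periodic for $f$, and the pair $(f,\beta)$ is not isotrivial, then $(f,\beta)$ is eventually stable.
\end{conj}

We prove it in characteristic $p>0$ whenever $f$ has an infinite critical orbit. Since $f$ may be inseparable, we first say what this means.

\begin{defn}
Write $f(z)=g(z)^q$, where $q$ is a power of $p$ and $g\in\Kbar(z)$ is separable. The {\bf critical points} of $f$ are the ramification points of $g$. A point is {\bf post-critical} if it equals $f^i(c)$ for a critical point $c$ and some $i\geq1$, and {\bf wandering} if its forward orbit is infinite. We call $f$ {\bf post-critically finite} if no critical point is wandering.
\end{defn}

\begin{thm}\label{main-simple}
Let $K$ be a finitely generated field of characteristic $p$, and let $f\in K(z)$ be a rational function of degree at least $2$ that is not post-critically finite. Then $(f,\beta)$ is eventually stable for every $\beta\in\bP^1(K)$ that is not periodic.
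\end{thm}

Every rational function over $\overline{\mathbb F}_p$ is post-critically finite, so this is the case $k=\Fp$ of the following statement.

\begin{thm}\label{main}
Let $K$ be a finitely generated extension of a field $k$ of characteristic $p$. Let $f\in K(z)$ have degree at least $2$. Suppose that $f$ is not post-critically finite and is not conjugate over $\Kbar$ to an element of $\overline k(z)$. Then $(f,\beta)$ is eventually stable for every $\beta\in\bP^1(K)$ that is not periodic.
\end{thm}

The hypothesis on critical orbits cannot be omitted. Tucker and Zhu \cite{TZ} recently observed that $(z^6,-1)$ is not eventually stable over $\mathbb Q$, and their example has an analog for the Carlitz module $C_t(z)=tz+z^p$. Take $f=C_{t(t+1)}$ and let $\beta\ne0$ be a $t$-torsion point. Then $f^{-n}(\beta)$ contains points with annihilator $t^{n+1}(t+1)^j$ for each $0\le j\le n$, so it has at least $n+1$ Galois orbits. Thus Conjecture \ref{conj} fails for some post-critically finite maps.

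Jones and Levy \cite[Theorem 1.3]{JL} proved eventual stability for maps that have good, purely inseparable reduction at a place with finite residue field. Hamblen, Jones, and Madhu \cite{HJM} treated $(z^d+c,0)$ for nonconstant $c$ and $p\nmid d$. Non-isotrivial unicritical polynomials of prime power degree over function fields of characteristic $0$ are treated in \cite{BDGHT}. All of these results use a valuation at which $f$ reduces to a power map, and a general $f$ has no such valuation.

Carney, Hindes, and Tucker \cite{CHT} proved a finiteness theorem for integral points in forward orbits in characteristic $p$. Combined with Theorem \ref{main-simple}, it yields the following analog of a conjecture of Sookdeo \cite{Soo}.

\begin{thm}\label{sook}
Let $K$ be a finite extension of $\Fp(t)$, let $S$ be a finite set of places of $K$, and let $f$ be as in Theorem \ref{main-simple}. Let $\beta,\gamma\in\bP^1(K)$ with $\gamma$ wandering. Then $\bigcup_n f^{-n}(\beta)$ contains only finitely many points that are $S$-integral relative to $\gamma$.
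\end{thm}

They also proved a finite index theorem for quadratic polynomials in odd characteristic, assuming eventual stability \cite[Theorem 7.6]{CHT}. We remove that assumption and allow $p=2$. Let $G_\infty(\beta)$ be the Galois group of $\bigcup_nK(f^{-n}(\beta))$ over $K$, and let $T^2_\infty$ be the infinite rooted binary tree.

\begin{thm}\label{index}
Let $K$ be a finitely generated field of characteristic $p$, and let $f\in K(z)$ have degree $2$ and exactly one wandering critical point. If $\beta\in\bP^1(K)$ is neither periodic nor post-critical, then $G_\infty(\beta)$ has finite index in $\Aut(T^2_\infty)$.
\end{thm}

When $p=2$, a quadratic map has at most one critical point, so this applies to every quadratic rational function that is not post-critically finite.

We now describe the proof of Theorem \ref{main} for separable $f$. Let $(\alpha_n)$ be a backward orbit of $\beta$, let $D_n=[K(\alpha_n):K]$, and let $r_n$ be the normalized degree of the different of $K(\alpha_n)/K$. Call $n$ deficient if $D_n<dD_{n-1}$. Ramification at one level forces conjugate points to be close at all later levels. Equidistribution limits how close each pair can be, so a later shortage of conjugates reduces the ramification by a definite factor. On the other hand, after about $\log\log D_n$ consecutive non-deficient levels, the ramification is nearly maximal. Hence deficient levels, if there are infinitely many, are frequent, and we deduce that $r_n=o(\log D_n)$. This contradicts a lower bound for $r_n$ obtained from symmetric differentials.

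Two further difficulties arise when $p\le d$. First, a place of bad reduction contributes at most $1$ to $r_n$ when it is tamely ramified, but wild ramification can contribute at every level. We pass to an auxiliary field with small different and bound the remaining wild ramification by cross ratios. Second, if $f$ is inseparable, the lower bound for $r_n$ is not available. In that case we show that a backward orbit must leave $\Ksep$, and then compute the different exactly at the good places.

The use of symmetric differentials to bound discriminants follows Vojta \cite{Voj} and Kim \cite{Kim}, and our auxiliary differential polynomials are in the spirit of Osgood \cite{Osg}. Riccati equations were used in arithmetic dynamics by Hindes and Jones \cite{HJ}. In characteristic $0$, the growth of the genus of curves of small canonical height has been studied by Ji and Xie \cite{JX}.

Section \ref{prelim} contains reductions and notation. In Section \ref{pairs} we study pairs of inverse images and obtain upper bounds for ramification. Inseparable maps are treated in Section \ref{insep}. Section \ref{lower} gives the lower bounds, and Section \ref{sep} completes the proof of Theorem \ref{main}. Theorems \ref{sook} and \ref{index} are proved in Section \ref{apps}.

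\section{Preliminaries}\label{prelim}

\subsection{Reductions}\label{red}
The conjugacy class of $f$ is a point of the affine moduli variety $M_d$ of \cite{Sil}, and one of its coordinates, say $t_1$, is transcendental over $k$. Extend it to a transcendence basis $t_1,\dots,t_r$ of $K/k$. Replace $k$ by the algebraic closure of $k(t_2,\dots,t_r)$, and $K$ by its compositum with this field. Thus we may assume that $k$ is algebraically closed, that $K$ is the function field of a smooth projective curve $B$ over $k$, of genus $g_B$, and that $f$ is not isotrivial.

Let $h$ be the Weil height and $\hh=h+O(1)$ the canonical height of $f$. By Baker's theorem \cite{Bak}, over each finite extension of $K$ only finitely many points have sufficiently small canonical height. In particular wandering points have positive canonical height. Put $d_s=\deg g=d/q$, let $R=\sum m_c[c]$ be the ramification divisor of $g$, and extend $\hh$ linearly to divisors. Then
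\[ L:=\hh(R)>0. \]

Fix a backward orbit, that is, a sequence with $\alpha_0=\beta$ and $f(\alpha_n)=\alpha_{n-1}$. Put $K_n=K(\alpha_n)$ and $D_n=[K_n:K]$. It suffices to prove, for every backward orbit, that
\begin{equation}\label{goal}
\inf_n D_n/d^n>0,\quad\text{or equivalently}\quad D_n=dD_{n-1}\text{ for all large }n.
\end{equation}
Indeed, call $\alpha$ stable if every point of $f^{-m}(\alpha)$ has degree $d^m$ over $K(\alpha)$, for all $m$. Inverse images of stable points are stable. By \eqref{goal} and K\"onig's lemma, all points of some $f^{-N}(\beta)$ are stable, and then $f^n(z)=\beta$ has at most $d^N$ factors.

Statement \eqref{goal} is unaffected by finite extensions of $K$, by changes of coordinates, and by replacing $(K,\beta)$ with $(K_N,\alpha_N)$. The $\alpha_n$ are distinct, and each of the finitely many critical orbits contains only finitely many of them. So we assume that \emph{$\beta$ is not post-critical}. Since $\hh(\alpha_n)\to0$, the heights $h(\alpha_n)$ are bounded, and $D_n\to\infty$ by Baker's theorem.

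The separable closure of $K$ in $K_n$ is $F_n=K(\alpha_n^{q^n})$. Put $e_n=[F_n:F_{n-1}]\le d_s$, and call $n$ {\bf deficient} if $e_n<d_s$.

Choose $t\in K\setminus K^p$, and extend $\partial=d/dt$ to $\Ksep$. Let $T$ be the tangent bundle of $\bP^1$. For $x\in\bP^1(\Ksep)$ we regard $\partial x$ as an element of $T_x$. Differentiating the coefficients of $f$ gives a global section $\dot f$ of $f^*T$. The morphism
\[ \Phi:T\to T,\qquad \Phi(x,w)=\bigl(f(x),\,df_x(w)+\dot f(x)\bigr) \]
sends $(x,\partial x)$ to $(f(x),\partial(f(x)))$. A global vector field $\xi$ over $\Kbar$ is {\bf invariant} if $\xi\circ f=df(\xi)+\dot f$. For $j\geq1$ we have
\begin{equation}\label{eta}
\eta\in H^0(\bP^1,T^{\otimes j}),\quad \eta\circ f=df^{\otimes j}(\eta)\quad\Longrightarrow\quad\eta=0,
\end{equation}
because such an $\eta$ vanishes at every post-critical point.

\begin{lem}\label{descent}
In proving \eqref{goal}, we may assume that no invariant vector field $\xi$ satisfies $\xi(\beta)=\partial\beta$.
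\end{lem}
\begin{proof}
The conditions on $\xi$ are linear equations over $K$, so if there is a solution, there is one over $K$. The derivation $\partial+\xi(z)\,d/dz$ of $\cO_{\bP^1_K}$ then commutes with $f^*$ and preserves the ideal of $\beta$. Its $p$-th power kills $K$, so it is a vector field, and it vanishes by \eqref{eta}. By Cartier descent, $(\bP^1,f,\beta)$ descends to $K^p$. The descended curve has genus $0$ and a rational point. Hence $f$ and $\beta$ are defined over $K^p$ in a suitable coordinate, and we replace $K$ by $K^p$. This can happen only finitely often, since $t_1\notin\bigcap_jK^{p^j}=k$.
\end{proof}

The conclusion of Lemma \ref{descent} persists under finite separable extensions of $K$. After making one, we assume that the critical points are defined over $K^\dagger=K^{1/p^\nu}$ for some $\nu\ge0$.

\subsection{Places and heights}
We let $u$ range over the valuations of $\Kbar$ that extend the normalized valuations of $K$, and put $|z|=e^{-u(z)}$. Give the set of $u$ over each place of $K$ its invariant probability measure, and write $\int$ for the integral over all $u$. Then $\int u(z)=0$ and $\int u(z)^+=h(z)$ for $z\neq0$, where $a^+=\max(a,0)$. Let $\lambda(x,y)\geq0$ be minus the logarithm of the chordal distance at $u$, and let $\|\cdot\|$ be the corresponding norm on $T$. We write $x\equiv y$ if $\lambda(x,y)>0$.

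Let $S$ be a nonempty finite set of places of $K$ outside of which the following hold: a fixed homogeneous lift of $f$ has integral coefficients and unit resultant, $g$ has separable reduction, distinct critical points have distinct reductions, and $t$ is regular with $dt\neq0$. The places outside $S$ are called {\bf good}. We write $\int=\int_S+\int_\good$, and $1_S$ is the indicator function of the places over $S$. The letter $C$ denotes constants depending only on the data fixed so far.

At good places, counting inverse images with multiplicity, we have
\begin{gather}
\lambda(f(x),y_0)=\sum_{f(y)=y_0}\lambda(x,y),\label{pull}\\
-\log\|dg_x\|=\sum_cm_c\lambda(x,c)=\sum_{g(y)=g(x),\ y\ne x}\lambda(x,y)\qquad(x\text{ not critical}).\label{jac}
\end{gather}
Over $S$, the three expressions in \eqref{jac} agree up to $O(1)$, and
\begin{equation}\label{lip}
\lambda(g(x),g(y))\ge\lambda(x,y)-C.
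\end{equation}

\subsection{The different}
We refer to \cite[Chapters III and IV]{Ser}. For a finite separable extension $F/K$, let $E(F)$ be the ramification index at $u$, let $\delta(F)$ be the value of $u$ on the different, and put $\dl(F)=\delta(F)-1+1/E(F)\geq0$. These are functions of $u$. If $F\subseteq F'$ and $\pi$ is a uniformizer of $F'$ at $u$, then
\begin{equation}\label{hilb}
\delta(F')-\delta(F)=\sum_{\sigma\ne1}u(\sigma\pi-\pi),\qquad
\dl(F')-\dl(F)=\sum_{\sigma\ne1}u\Bigl(\frac{\sigma\pi}{\pi}-1\Bigr),
\end{equation}
where $\sigma$ runs over the embeddings of the completion of $F'$ over that of $F$. Expanding in powers of $\pi$ shows that for $x\in\bP^1(F')$ and $\varphi\in F'^*$,
\begin{equation}\label{move}
u(\sigma\pi-\pi)\le\lambda(x,\sigma x),\qquad
u\Bigl(\frac{\sigma\pi}{\pi}-1\Bigr)\le u\Bigl(\frac{\sigma\varphi}{\varphi}-1\Bigr).
\end{equation}
At good places we also have
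\begin{equation}\label{deriv}
\log\|\partial x\|\le\delta(F)\qquad\text{for }x\in\bP^1(F).
\end{equation}
The different divides the derivative of any integral equation for an integral generator. So if $G\in K(z)$ has good reduction at $u$, $G(x)\in\bP^1(F)$, and $dG_x\ne0$, then
\begin{equation}\label{step}
\delta(F(x))-\delta(F)\le-\log\|dG_x\|.
\end{equation}
At a place of bad reduction this holds up to a constant depending only on $G$.

We put
\[ \delta_n=\delta(F_n),\qquad r_n=\int\delta_n,\qquad\rho_n=\int_\good(\delta_n-\delta_{n-1}). \]
If $f$ is separable, the product formula gives $\int-\log\|df_x\|=2h(f(x))-2h(x)$. So \eqref{step} gives $r_n-r_{n-1}\le C$. Since $r_n=r_{n-1}$ when $e_n=1$,
\begin{equation}\label{trivial}
r_n\le C\log D_n\qquad\text{if $f$ is separable}.
\end{equation}

\section{Pairs of inverse images}\label{pairs}

For $\ell\ge0$, let $Z_\ell\subset\bP^1\times\bP^1$ be the reduced curve that is the closure of
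\[ \{(x,y)\;|\;f^{\ell+1}(x)=f^{\ell+1}(y),\ f^\ell(x)\ne f^\ell(y)\}. \]
If $W$ is an irreducible component of $Z_\ell$ over $\Kbar$, its two projections are separable and have the same degree $m_W$. We have $\sum_Wm_W=(d_s-1)d_s^\ell$.

\begin{lem}\label{comp}
There is an $\ell_0$ such that for $\ell\ge\ell_0$, every component of $Z_\ell$ is the full inverse image of a component of $Z_{\ell_0}$ under $f^{\ell-\ell_0}\times f^{\ell-\ell_0}$.
\end{lem}
\begin{proof}
The number of components is nondecreasing in $\ell$, and we must show that it is bounded. It suffices to find $j$ such that $m_W\ge d_s^{\ell-j}/2$ whenever $\ell\ge j$.

Let $c$ be a wandering critical point. Any orbit enters the orbit of $c$ from outside at most once. So for large $j$, the point $\gamma=f^j(c)$ has the property that $f^{-1}(f(\gamma))$ contains no critical point, and no post-critical point other than $\gamma$.

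Write $f^\ell(z)=G(z^{q^\ell})$ with $G$ separable. Let $(x,y)$ be a generic point of $W$, and put $\tilde x=x^{q^\ell}$, $\tilde y=y^{q^\ell}$, and $y_0=G(\tilde y)$. By the choice of $\gamma$, the Galois closure $\Omega$ of $\Kbar(y_0,\tilde x)$ over $\Kbar(y_0)$ is unramified above $y_0=\gamma$. By L\"uroth's theorem, the field $\Omega\cap\Kbar(\tilde y)$ gives a decomposition $G=G_1\circ G_2$ with $G_1$ unramified above $\gamma$, and
\[ m_W\ge[\Omega(\tilde y):\Omega]=\deg G_2. \]
Consider the sum of $e-1$ over the ramification indices $e$ of $G$ above $\gamma$. It is at most $2\deg G_2-2$, by Riemann--Hurwitz for $G_2$. The points coming from $f^{-(\ell-j)}(c)$ contribute at least $d_s^{\ell-j}$ to it. The bound follows.
\end{proof}

After a finite separable extension of $K$, we assume that all components of $Z_{\ell_0}$ are stable under $\Aut(\Kbar/K)$. For $\ell\ge\ell_0$ and $n\geq1$, put
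\[ \theta(n,\ell)=\prod_{i=\ell_0+1}^{\ell}\frac{e_{n+i}}{d_s}. \]
Let $X(n,\ell)$ be the set of conjugates $y$ of $\alpha_{n+\ell}$ over $K_{n-1}$ with $f^\ell(y)\ne\alpha_n$. For these $y$ we have $(\alpha_{n+\ell},y)\in Z_\ell$. Since $\beta$ is not post-critical, each component $W$ contains exactly $m_W$ points with first coordinate $\alpha_{n+\ell}$, and they lie on no other component.

Any point has at most $\prod_{i=\ell_0+1}^\ell e_{n+i}$ inverse images under $f^{\ell-\ell_0}$ that are conjugate to $\alpha_{n+\ell}$. So Lemma \ref{comp} gives
\begin{equation}\label{count}
\#\{y\in X(n,\ell)\;|\;(\alpha_{n+\ell},y)\in W\}\le\theta(n,\ell)\,m_W.
\end{equation}
Apply \eqref{hilb} to $F_{n+\ell}/F_{n-1}$ and to $F_{n+\ell}/F_n$, subtract, and use \eqref{move} with $x=\alpha_{n+\ell}^{q^{n+\ell}}$. We obtain
\begin{equation}\label{diffpair}
\delta_n-\delta_{n-1}\le q^{n+\ell}\sum_{y\in X(n,\ell)}\lambda(\alpha_{n+\ell},y).
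\end{equation}

\subsection{The good places}
Let $\Delta$ be the diagonal and put $\iota(W)=\hh(W\cdot\Delta)/m_W\geq0$. Since $Z_0\cdot\Delta=R$ and $(f^\ell\times f^\ell)^*Z_0=q^\ell Z_\ell$, we have
\begin{equation}\label{iota}
\sum_{W\subseteq Z_\ell}m_W\,\iota(W)=L/q^\ell.
\end{equation}

\begin{lem}\label{equi}
Let $(x_n,y_n)$ be distinct points of a component $W$ of $Z_\ell$ with $\hh(x_n)\to0$. Then
\[ \limsup_n\int_\good\lambda(x_n,y_n)\le\iota(W). \]
If $\lambda(x_n,y_n)$ is uniformly bounded over $S$, then these integrals converge to $\iota(W)$.
\end{lem}
\begin{proof}
We may extend $K$ so that $W$ is defined over it. Let $\mathcal L$ be $\cO(1)$ with the canonical metrics attached to our lift of $f$, so that $\mathcal L^2=0$. On $W$, the bundles $x^*\mathcal L$ and $y^*\mathcal L$ have isometric $d^{\ell+1}$-th powers. Hence all their intersection numbers vanish.

Let $\mathcal G$ be minus the logarithm of the norm of the section $x_0y_1-x_1y_0$ of $x^*\mathcal L\otimes y^*\mathcal L$. Then $\mathcal G=\lambda$ at good places, $\mathcal G=\lambda+O(1)$ over $S$, and $\int\mathcal G(x_n,y_n)=2\hh(x_n)\to0$. Let $\mu_v$ be the probability measure $c_1(x^*\mathcal L)_v/m_W$. Computing the zero intersection number with $x^*\mathcal L$ by means of our section \cite{CLT} gives
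\[ \hh(W\cdot\Delta)+m_W\sum_{v\in S}\int\mathcal G\,d\mu_v=0. \]
The good places contribute nothing here, since the reduction of $W$ at a good place does not contain the diagonal.

By the equidistribution theorem for generic small sequences over function fields \cite[Theorem 1.1]{Gub}, the Galois orbits of $(x_n,y_n)$ converge weakly to $\mu_v$. Applying this to the continuous truncations $\min(\mathcal G,M)$ and letting $M\to\infty$ gives $\liminf\int_S\mathcal G(x_n,y_n)\ge-\iota(W)$. If $\mathcal G(x_n,y_n)$ is bounded over $S$, the same argument gives convergence.
\end{proof}

Combining Lemma \ref{equi} with \eqref{count}, \eqref{diffpair}, and \eqref{iota} for $\ell=\ell_0+1$ gives the following.

\begin{prop}\label{drop}
As $n\to\infty$ through integers for which $n+\ell_0+1$ is deficient,
\[ \rho_n\le q^n\bigl((1-1/d_s)L+o(1)\bigr). \]
\end{prop}

\subsection{Cross ratios}
We also need an estimate that is uniform in $\ell$ and applies over $S$. It rests on the next lemma, a form of the quasi-equivalence of heights on a curve (compare \cite{Hab}).

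\begin{lem}\label{hodge}
Let $W$ be a smooth irreducible projective curve over $\Kbar$. Let $M\ge1$, let $\psi:W\to\bP^1$ have degree $N\ge36M$, and let $\phi:W\to\bP^r$ satisfy $\deg\phi^*\cO(1)\le M$. For $i=1,2$, let $\cS_i\subset W(\Kbar)$ be a finite set of at least $2N^2$ points on which $\psi$ is injective, $h\circ\psi\le M$, and $h\circ\phi$ is a constant $H_i\le M$. Then
\[ |H_1-H_2|\le32M^{3/2}N^{-1/2}. \]
\end{lem}
\begin{proof}
A general linear projection to $\bP^1$ defined over $k$ preserves the heights of finitely many given points. So we may assume that $r=1$, and also that $\phi$ is nonconstant. Let $Y$ be the image of $(\psi,\phi)$. Let $n_1\le N$ and $n_2\le M$ be the degrees of its first and second projections, so that $n_2/n_1\le M/N$. The curve $Y$ has at most $N^2$ singular points. Hence $\cS_1$ gives $J=N^2$ distinct smooth points $P_1,\dots,P_J$ of $Y$.

Extend $K$ so that everything is defined over it, and divide intersection numbers by the degree of the extension. Let $\cY$ be the closure of $Y$ in $B\times\bP^1\times\bP^1$, and let $\widetilde\cY$ be the minimal resolution of its normalization. Let $\Psi$ and $\Upsilon$ be the pullbacks of a point under the two maps to $\bP^1$, and let $\cF$ be the class of a fiber over $B$. Write the height of the equation of $Y$ as $n_1\tau$. Then $\Psi^2=\Upsilon^2=0$, $\Psi\cdot\Upsilon=n_1\tau$, and
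\[ \omega_{\cY/B}\equiv(n_2-2)\Psi+(n_1-2)\Upsilon+n_1\tau\cF. \]
The pullback of $\omega_{\cY/B}$ exceeds $\omega_{\widetilde\cY/B}$ by an effective divisor lying over the singular locus of $\cY$, by the conductor formula and the minimality of the resolution. So adjunction on the section $P_j$ gives $-P_j^2\le N(2M+\tau)$.

The divisors $G_1=\Upsilon-(n_2/n_1)\Psi$ and $G_2=J^{-1}\sum P_j-\Psi/n_1$ have degree zero on the generic fiber. Since distinct sections meet nonnegatively,
\[ -G_1^2=2n_2\tau,\qquad -G_2^2\le\frac{2M+\tau}{N}+\frac{2M}{n_1},\qquad |G_1\cdot G_2-(H_1-\tau)|\le\frac{M^2}{N}. \]
The Hodge index theorem gives $(G_1\cdot G_2)^2\le G_1^2G_2^2$, and so
\[ |H_1-\tau|\le M^2/N+3(\tau+M)\sqrt{M/N}. \]
As $N\ge36M$, this implies $\tau\le4M$ and then $|H_1-\tau|\le16M^{3/2}N^{-1/2}$. The same holds for $H_2$.
\end{proof}

Suppose now that $f$ is separable. Let $\zeta_1\neq\zeta_2$ be elements of $k$ and put $A=f^{-\ell}(\{\zeta_1,\zeta_2\})$. With the usual convention for cross ratios involving $\infty$, define
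\[ U_{a,a'}(x,y)=\frac{(y-a)(x-a')}{(y-a')(x-a)}-1,\qquad
\lambda_A(x,y)=\min_{a\ne a'\in A}u\bigl(U_{a,a'}(x,y)\bigr)^+. \]

\begin{prop}\label{wild}
If $\ell$ is sufficiently large and $D_n\ge d^{40\ell}$, then
\[ \sum_{y\in X(n,\ell)}\int\lambda_A(\alpha_{n+\ell},y)\le C\bigl(\theta(n,\ell)+d^{-\ell}\bigr), \]
uniformly in $n$, $\ell$, $\zeta_1$, and $\zeta_2$.
\end{prop}
\begin{proof}
Put $x=\alpha_{n+\ell}$. If $(x,y)\in Z_\ell$, then neither $x$ nor $y$ lies in $A$, since $\alpha_{n-1}$ is not $K$-rational. We first show that
\begin{equation}\label{total}
\sum_{(x,y)\in Z_\ell}\int\lambda_A(x,y)\le C,
\end{equation}
where the sum is over $y$. Fix $y_0\ne\alpha_n$ with $f(y_0)=\alpha_{n-1}$, and put $\chi_0=U_{\zeta_1,\zeta_2}(\alpha_n,y_0)$. Fix a place $u$, and choose a coordinate on the source of $f^\ell$ with $\infty\in A$. Let $\mathbb D$ be the largest open disc about $x$ that misses $A$, and let $\varrho$ be its radius. Taking $a'=\infty$ shows that $\lambda_A(x,y)\le\log^+(\varrho/|x-y|)$.

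The function $\chi(z)=U_{\zeta_1,\zeta_2}(\alpha_n,f^\ell(z))$ vanishes at $x$, and $1+\chi$ has no zeros or poles in $\mathbb D$. Hence $|\chi|<1$ on $\mathbb D$. Jensen's inequality for $\chi-\chi_0$ on $\mathbb D$ now gives
\[ \sum_{f^\ell(y)=y_0}\lambda_A(x,y)\le u(\chi_0)^+. \]
Since $h(\chi_0)\le h(\alpha_n)+h(y_0)\le C$, we obtain \eqref{total}.

Next, $\int\lambda_A=h\circ\phi_1-h\circ\phi_2$, where $\phi_1=[1:(U_{a,a'})]$ and $\phi_2=[(U_{a,a'})]$. Both heights are Galois invariant, since $A$ is. The set $A$ has at most $2d^\ell$ points, all of bounded height. So on the normalization of a component $W$ of $Z_\ell$, the maps $\phi_i$ have degree at most $M=Cd^{2\ell}$, and their values at our points $(x,y)$ have height at most $M$.

Let $\psi$ be the first projection followed by $f^{10\ell}$. Its degree $N$ lies between $d^{10\ell}$ and $d^{11\ell+1}$. On the conjugates of any one $(x,y)\in W$ it takes at least $D_n/d^{10\ell}\ge2N^2$ values, all of bounded height. By Lemma \ref{hodge}, the $m_W$ numbers $\int\lambda_A(x,y)$ with $(x,y)\in W$ differ from one another by at most $Cd^{-2\ell}$. The proposition follows from this, \eqref{count}, and \eqref{total}.
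\end{proof}

\section{Proof of Theorem \ref{main} for inseparable maps}\label{insep}

In this section $q>1$.

\begin{lem}\label{leave}
Some $\alpha_n$ is inseparable over $K$.
\end{lem}
\begin{proof}
Suppose not. Since $D_n\to\infty$, the set $X(n,\ell_0+1)$ is nonempty for infinitely many $n$. So some component $W'$ of $Z_{\ell_0+1}$ has infinitely many $\Ksep$-points. By Lemma \ref{comp}, it is the full inverse image of a component $W$ of $Z_{\ell_0}$. The curve $W$ also has infinitely many $\Ksep$-points, so it has an absolutely irreducible equation $H(X,Y)=0$ over $\Ksep$.

As $df=0$, we have $\partial(f(x))=\dot f(x)$ for $x\in\Ksep$. Differentiating $H(f(x),f(y))=0$ gives
\[ \dot H(X,Y)+H_X(X,Y)\dot f(x)+H_Y(X,Y)\dot f(y)=0,\qquad X=f(x),\ Y=f(y). \]
This holds at infinitely many points of $W'$, and hence on all of $W'$. Also $H_X\ne0$ on $W$, since the projections of $W$ are separable.

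Fix a general point $(X,Y)\in W$ and a point $y\in f^{-1}(Y)$. Then $x$ can be any point of $f^{-1}(X)$. Thus $\dot f$ is constant on the general fiber of $f$. Since $\dot f\in\Kbar(z^q)$ and $\Kbar(z^q)/\Kbar(f)$ is separable, we have $\dot f=\xi\circ f$ for a rational vector field $\xi$. It is regular because $\dot f$ is. So $\xi$ is invariant and $\xi(\beta)=\dot f(\alpha_1)=\partial\beta$, contrary to Lemma \ref{descent}.
\end{proof}

\begin{proof}[Proof of \eqref{goal} when $q>1$]
If $\alpha_N$ is inseparable over $K$, then $K\subseteq K_N^p$ and $\alpha_N\notin K_N^p$. Now $\alpha_N$ is a rational function of $\alpha_{N+m}^{q^m}$ with coefficients in $K$. So $\alpha_{N+m}^{q^m}$ is not a $p$-th power in the separable closure of $K_N$, and $K_{N+m}/K_N$ has inseparable degree $q^m$. It remains to show that only finitely many $n$ are deficient.

For large $N$ we have $K^\dagger\subseteq K_N^p$. Replace $(K,\beta)$ by $(K_N,\alpha_N)$, and choose $t$ and $S$ afresh. Then $f$ and its critical points are defined over $K^p$, while $\partial\beta\ne0$. Enlarge $S$ so that $\|\partial\beta\|=1$ at good places.

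Put $x_n=\alpha_n^{q^n}$. Then $x_{n-1}=g_n(x_n)$, where $g_n\in K^p(z)$ is obtained by raising the coefficients of $g$ to the power $q^n$. By the chain rule, at good places
\[ \log\|\partial x_n\|=-\sum_{i=1}^nq^i\log\|dg_{\alpha_i}\|. \]
This is a lower bound for $\delta_n$ by \eqref{deriv} and an upper bound by \eqref{step}. Hence, by \eqref{jac},
\begin{equation}\label{exact}
\rho_n=q^n\sum_{(\alpha_n,y)\in Z_0}\int_\good\lambda(\alpha_n,y).
\end{equation}

Now consider a place over $v\in S$ and a critical point $c$. Since $q\ge2$, \eqref{lip} shows that $\lambda(f(x),f(y))\ge\lambda(x,y)$ whenever $\lambda(x,y)\ge2C$. Therefore
\[ \lambda(\alpha_n,c)\le\max\bigl(2C,\lambda(\beta,f^n(c))\bigr). \]
The right side is bounded, because $f^n(c)$ lies in the closed set $\bP^1(K_v^p)$ and $\beta$ does not. By \eqref{jac}, the terms $\lambda(\alpha_n,y)$ in \eqref{exact} are bounded over $S$. Lemma \ref{equi} and \eqref{iota} now give $\rho_n/q^n\to L$. By Proposition \ref{drop}, only finitely many $n$ are deficient.
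\end{proof}

\section{Lower bounds for ramification}\label{lower}

From now on $f$ is separable. Put $w_n=\partial\alpha_n$ and $J_n=(\alpha_n,w_n)\in T$, so that $\Phi(J_n)=J_{n-1}$. We use affine coordinates $(z,w)$ on $T$, and consider only $n$ with $D_n>1$. Comparing the divisors of $d\alpha_n$ and $dt$ gives
\begin{equation}\label{hw}
h(w_n)\le r_n+C.
\end{equation}
If $c$ is a critical point and $m\ge1$, then $\Phi^m$ contracts $T_c$ to a single point $Q_m(c)\in T(K^\dagger)$ lying over $f^m(c)$.

\subsection{A zero estimate}
Call $n$ {\bf $(a,b)$-generic} if $P(J_n)\ne0$ for every nonzero $P\in K^\dagger[z,w]$ of degree at most $a$ in $z$ and at most $b$ in $w$.

\begin{lem}\label{generic}
For each $b\geq1$ there is a constant $C_b$ with the following property. If $a\ge2$ and $D_n\ge C_ba$, then some $i$ with $n\le i\le n+C_b\log a$ is $(a,b)$-generic.
\end{lem}
\begin{proof}
Suppose not. For each $i$ in the range, let $Y_i\subset T$ be a geometric component through $J_i$ of a curve $P=0$ as above. It is not a fiber of $T$, since $D_i>a$, so it has at most $b$ conjugates. Hence $Y_i$ and $\Phi(Y_{i+1})$ share at least $D_i/b^2$ conjugates of $J_i$. Both curves have degree $O_b(a)$ in $z$ and $O_b(1)$ in $w$. So for large $C_b$, B\'ezout's theorem gives $\Phi(Y_{i+1})=Y_i$.

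Let $\kappa_i\le b$ be the degree of $Y_i\to\bP^1$. As $\Phi$ is an isomorphism on general fibers, $\kappa_{i+1}\le\kappa_i$. We pass to a subinterval, about $1/b$ times as long, on which $\kappa_i$ is a constant $\kappa$. There $Y_{i+1}\to Y_i$ has degree $d$, and for general $x$,
\begin{equation}\label{fibers}
\text{$\Phi$ maps the fiber of $Y_{i+1}$ over $x$ onto the fiber of $Y_i$ over $f(x)$.}
\end{equation}

Let $\pi_i\le a$ be the degree of the polar divisor of the tautological section of $T$ on the smooth projective model of $Y_i$. Since $df$ and $\dot f$ are regular, $d\pi_i\le\pi_{i+1}$. After discarding the last $\log_da+1$ indices, we therefore have $\pi_i=0$. Then each $Y_i$ is finite over $\bP^1$ and has degree at most $2b$ in $z$, and \eqref{fibers} holds for all $x$.

Let $c$ be a wandering critical point. If $i$ and $i+m$ lie in our interval, \eqref{fibers} shows that the fiber of $Y_i$ over $f^m(c)$ is the single point $Q_m(c)$. For large $C_b$, the first two curves in the interval thus have too many common points to be distinct. So we have a curve $Y$ with $\Phi(Y)=Y$, and by \eqref{fibers} its fiber over $f^m(c)$ is a single point for every $m\geq1$.

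It follows that $Y\to\bP^1$ is purely inseparable. Thus $\kappa$ is a power of $p$, and $Y$ is given by $w^\kappa=\xi(z)$, where $\xi$ is a polynomial of degree at most $2\kappa$ and
\[ \xi\circ f=(f')^\kappa\xi+\dot f^\kappa. \]
If $\kappa>1$, differentiation gives $\xi'\circ f=(f')^{\kappa-1}\xi'$ with $\deg\xi'\le2\kappa-2$. Then $\xi'=0$ by \eqref{eta}, which contradicts the irreducibility of $w^\kappa-\xi(z)$. So $\kappa=1$ and $\xi$ is an invariant vector field. Since $Y$ contains some $J_i$, it contains $(\beta,\partial\beta)$, contrary to Lemma \ref{descent}.
\end{proof}

\subsection{Gaps between deficient levels}
For $Q=(y,y')$ put $\tau_j(Q)=\min(u(\alpha_j-y),u(w_j-y'))^+$. Given $j$, $m\geq1$, and a critical point $c$ with $f^m(c)\ne\infty$, call $u$ {\bf regular} if it is good, $\alpha_j$ is integral at $u$, and $\delta_j=\tau_j(Q_m(c))=0$ at $u$. This depends only on the restriction of $u$ to $K_j$.

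\begin{lem}\label{regular}
With this notation, the following hold.
\begin{itemize}
\item[(i)] Let $n=j+m$. At a regular place, $\delta_n-\delta_{n-1}\ge m_c\lambda(\alpha_n,c)$.
\item[(ii)] For each $\epsilon>0$ there are $b\geq2$ and $C_\epsilon$ such that, if $j$ is $(b,b)$-generic and $\Sigma\supseteq S$ is a finite set of places of $K$, then the integral of $\lambda(\alpha_j,f^m(c))$ over the regular places outside $\Sigma$ is at least
\[ (\hh(c)-\epsilon)d^m-C_\epsilon(r_j+\#\Sigma). \]
\end{itemize}
\end{lem}
\begin{proof}
(i) We may assume that $\alpha_n\equiv c$. The vectors $J_j=\Phi^m(J_n)$ and $\Phi^m(\alpha_n,0)$ in $T_{\alpha_j}$ are integral. The second is congruent to $Q_m(c)$ and the first is not. So their difference $d(f^m)_{\alpha_n}(w_n)$ has norm $1$. By \eqref{deriv}, $\delta_n\ge-\log\|d(f^m)_{\alpha_n}\|$. By \eqref{step} and $\delta_j=0$, we have $\delta_{n-1}\le-\log\|d(f^{m-1})_{\alpha_{n-1}}\|$. Subtract and use \eqref{jac}.

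(ii) Let $Q=(y,y')$ have coordinates in $K^\dagger$. For $P$ of degree at most $b$ in each variable, $P(Q)=0$ is one linear condition on $(b+1)^2$ coefficients, of height at most $b(h(y)+h(y'))$. By Siegel's lemma for function fields, it has a nonzero solution over $K^\dagger$ of height at most $(h(y)+h(y'))/b+C$. At every place,
\[ |P(J_j)|\le|P|\max(1,|\alpha_j|)^b\max(1,|w_j|)^b\,e^{-\tau_j(Q)}, \]
where $|P|$ is the largest absolute value of a coefficient. Since $P(J_j)\ne0$, the product formula and \eqref{hw} give
\begin{equation}\label{tang}
\int\tau_j(Q)\le\frac{h(y)+h(y')}{b}+Cb(r_j+1).
\end{equation}

The point $y=f^m(c)$ may be inseparable over $K$, so we extend $\partial$ by the Hasse derivative $\tilde\partial$ of order $p^\nu$ with respect to $t^{1/p^\nu}$. It agrees with $\partial$ on $\Ksep$. Put $E=E(K_j)$. Writing $\tilde\partial$ in terms of Hasse derivatives with respect to a uniformizer shows that
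\[ u(\tilde\partial\varphi)\ge u(\varphi)-C(\delta_j+1/E+1_S)\qquad\text{for }\varphi\in K_jK^\dagger. \]
Moreover $\tilde\partial$ preserves integrality in $K^\dagger$ at good places, so $h(\tilde\partial y)\le C(h(y)+1)$. With $Q'=(y,\tilde\partial y)$ and $\varphi=\alpha_j-y$, we get
\[ u(\alpha_j-y)^+\le\tau_j(Q')+C(\delta_j+1/E+1_S). \]
The values of $u$ on $K_jK^\dagger$ are multiples of $1/(p^\nu E)$. So at a place that is not regular or lies over $\Sigma$,
\[ 1/E\le\delta_j+p^\nu\tau_j(Q_m(c))+\log^+|\alpha_j|+1_\Sigma. \]
The coordinates of $Q'$ and $Q_m(c)$ have height at most $Cd^m$; for $Q_m(c)$ this follows by induction from the formula for $\Phi$. By \eqref{tang}, the integral of $u(\alpha_j-y)^+$ over these excluded places is at most $Cd^m/b+Cb(r_j+\#\Sigma)$.

The integral over all places is $h(\alpha_j-y)\ge d^m\hh(c)-C$, and at regular places the integrand equals $\lambda(\alpha_j,y)$. Taking $b$ large proves (ii).
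\end{proof}

\begin{prop}\label{gaps}
If $n'$ is deficient and sufficiently large, there is a deficient $i$ with
\[ n'-C\log\log D_{n'}\le i<n'. \]
\end{prop}
\begin{proof}
Put $n=n'-\ell_0-1$ and $\epsilon=L/(8d^2)$, and take $b$ and $C_\epsilon$ from Lemma \ref{regular}. Let $m_1\geq 1$ be minimal such that $C_\epsilon(r_n+\#S)\le\epsilon d^{m_1}$, and $f^m(c)\ne\infty$ for all $m\ge m_1$ and all wandering critical points $c$. By \eqref{trivial}, $m_1\le C\log\log D_n=O(\log n)$. By Lemma \ref{generic}, there is a $(b,b)$-generic $j=n-m$ with $m_1\le m\le m_1+C$.

Suppose that no $i$ with $j<i\le n$ is deficient. Then the conjugates of $\alpha_n$ over $K_j$ make up all of $f^{-m}(\alpha_j)$. By \eqref{pull}, the integral of $\lambda(\alpha_n,c)$ over the regular places is $d^{-m}$ times that of $\lambda(\alpha_j,f^m(c))$. For wandering $c$, it is therefore at least $\hh(c)-2\epsilon$. At a good place, $\alpha_n$ is congruent to at most one critical point. So Lemma \ref{regular}(i) gives
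\[ \rho_n\ge L-2\epsilon(2d-2)\ge\Bigl(1-\frac1{2d}\Bigr)L. \]
For large $n$ this contradicts Proposition \ref{drop}.
\end{proof}

\subsection{The total different}

\begin{prop}\label{genus}
We have $\limsup_n r_n/\log D_n>0$.
\end{prop}
\begin{proof}
Let $m$ be large and put $N=3m$. Regard $f^i$ as a rational map from $B\times\bP^1$ to $\bP^1$ over $k$. Its coefficients have height $O(d^i)$, so its pencil has self-intersection $O(d^{2i})$ and is resolved by $O(d^{2i})$ blow-ups. Let $\cX_m$ be such a resolution of $f^m$, and let $\cX\to\cX_m$ be a further sequence of blow-ups resolving $f^N$. On $\cX$, let $\Gamma_m$ and $\Gamma$ be the fiber classes of $f^m$ and $f^N$, and let $\cF$ be the class of a fiber over $B$. Let $\omega$ be the canonical class of $\cX$, and let $\cE$ be the pullback of $\Omega^1_{\cX_m/k}$, with Chern classes $c_1,c_2$. Then
\[ \Gamma^2=0,\quad\Gamma\cdot\cF=d^N,\quad c_1\cdot\cF=\omega\cdot\cF=-2,\quad c_1\cdot\omega=c_1^2=O(d^{2m}),\quad c_2=O(d^{2m}). \]
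We claim that also
\begin{equation}\label{slopes}
c_1\cdot\Gamma\ge(mL-C)d^N,\qquad\omega\cdot\Gamma\le CNd^N.
\end{equation}

Apply the ramification formula to the separable map $\cX_m\to B\times\bP^1$ induced by $f^m$. It shows that $c_1$ is numerically the sum of $-2\Gamma_m+(2g_B-2)\cF$ and an effective divisor containing the closure of the ramification divisor $R_m$ of $f^m$. The class $\Gamma$ is nef, and its intersection number with a horizontal divisor is the sum of $h\circ f^N$ over the geometric points of that divisor on the generic fiber. Since $\hh(R_m)=mL$, the closure of $R_m$ contributes $mLd^N+O(d^m)$. For general $\zeta\in k$ we have $\Gamma_m\cdot\Gamma=d^mh(f^{N-m}(\zeta))\le Cd^N$. This proves the first inequality.

For the second, let $\zeta$ be transcendental over $k$. The generic fiber $f^N(z)=\zeta$ is a regular curve over $k(\zeta)$, with canonical degree $\omega\cdot\Gamma$. It is a separable cover of $B_{k(\zeta)}$ of degree $d^N$, obtained by taking $N$ successive inverse images of bounded height. The bound \eqref{step} does not require perfect residue fields, so each step adds at most $C$ to the normalized different. Riemann--Hurwitz completes the proof of \eqref{slopes}.

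For positive integers $b$ and $s$, put $\mathcal V=\Sym^b\cE\otimes\cO(\Gamma-s\cF)$ and $\Theta=\Gamma-s\cF+\frac b2c_1$. By Riemann--Roch,
\begin{align*}
\frac{2\chi(\mathcal V)}{b+1}&=2\chi(\cO_\cX)+\Theta\cdot(\Theta-\omega)+\frac{b(b+2)}{12}(c_1^2-4c_2)\\
&\ge d^N\bigl(b(mL-C)-2s-3Cm\bigr)-O_b(d^{2m}+s).
\end{align*}
Fix $b$ with $bL\ge12C$, and take $s=\lfloor bLm/4\rfloor$. Then $\chi(\mathcal V)>0$ for large $m$. On the generic fiber over $B$, we have $\cE\cong\cO\oplus\cO(-2)$, so $\mathcal V^\vee\otimes\omega$ is a sum of negative line bundles there. By Serre duality $H^2(\cX,\mathcal V)=0$, and so $\mathcal V$ has a nonzero section. On the generic fiber this section has the form $P(z,dz/dt)\,dt^b$, where $P\in K[z,w]$ has degree at most $d^N$ in $z$ and at most $b$ in $w$.

Given a large $n$, take $m=\lfloor\frac14\log_dD_n\rfloor$. By Lemma \ref{generic}, $P(J_i)\ne0$ for some $i$ with $n\le i\le n+Cm$. The smooth projective curve with function field $K_i$ maps to $\cX$ by $\alpha_i$, and has canonical degree $D_i(2g_B-2+r_i)$. Our section pulls back to a nonzero $b$-fold differential on this curve with values in $\cO(\Gamma-s\cF)$. Taking degrees gives
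\[ b(2g_B-2+r_i)+h(\alpha_{i-N})-s\ge0. \]
Thus $r_i\ge Lm/4-C$, while $\log D_i\le Cm$.
\end{proof}

\section{Proof of Theorem \ref{main} for separable maps}\label{sep}

Suppose that \eqref{goal} fails, so that infinitely many integers are deficient. We show that $r_n=o(\log D_n)$, which contradicts Proposition \ref{genus}.

Let $n$ be large, and put $s=\log D_n$ and $\ell=\lceil(\log s)^2\rceil$. Let $n_0$ be minimal with $D_{n_0}\ge d^{40\ell}$. Then $n_0<n$, $n_0\to\infty$ with $n$, and $r_{n_0}\le C\ell$ by \eqref{trivial}.

Let $n_0\le i\le n+\ell$, and let $i'$ be the least deficient integer greater than $i$. Proposition \ref{gaps} gives
\[ i'-i\le C\log\log D_{i'}\le C\log\bigl(s+(\ell+i'-i)\log d\bigr), \]
and hence $i'-i\le C\log s$. Since $\ell/\log s\to\infty$, it follows that $\theta(i,\ell)\to0$ as $n\to\infty$, uniformly for $n_0<i\le n$. The set $X(i,\ell)$ is empty unless $e_i\ge2$, which happens for at most $s/\log2$ values of $i\le n$. Proposition \ref{wild} therefore gives
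\begin{equation}\label{small}
\sum_{n_0<i\le n}\ \sum_{y\in X(i,\ell)}\int\lambda_A(\alpha_{i+\ell},y)=o(s),
\end{equation}
uniformly in the constants $\zeta_1,\zeta_2$ that define $A$.

Choose distinct $\zeta_1,\dots,\zeta_4\in k$, none of which is congruent at a place over $S$ to a point $f^j(c)$ with $c$ critical and $1\le j\le\ell$. Put $A=f^{-\ell}(\{\zeta_1,\zeta_2\})$ and $A'=f^{-\ell}(\{\zeta_3,\zeta_4\})$.

We first treat the good places. At such a place, a point $x$ cannot be congruent both to a point of $A$ and to a point of $A'$. If it is congruent to no point of $A$, then writing $U_{a,a'}$ in terms of chordal distances shows that $\lambda_A(x,y)\ge\lambda(x,y)$. So $\lambda\le\lambda_A+\lambda_{A'}$. By \eqref{diffpair} and \eqref{small},
\begin{equation}\label{goodsmall}
\int_\good\delta_n\le r_{n_0}+o(s)=o(s).
\end{equation}

Now consider the places over $S$. The field $K'=K(A)$ is separable over $K$, and we claim that
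\begin{equation}\label{aux}
\delta(K')\le C\ell^2\qquad\text{over }S.
\end{equation}
If $f^j(x)\in\{\zeta_1,\zeta_2\}$ with $1\le j\le\ell$, then \eqref{lip} and the choice of the $\zeta_i$ give $\lambda(x,c)\le C\ell$ for every critical point $c$. By \eqref{jac} and \eqref{step}, $\delta(K(a))\le C\ell^2$ for every $a\in A$. If a separable extension $F/K$ is ramified at $u$, the largest upper ramification break of the Galois closure of its completion is
\[ \dl(F)+\max_{\sigma\ne1}u(\sigma\pi/\pi-1); \]
see \cite[Appendice]{Del}. By \eqref{hilb}, this lies between $\dl(F)$ and $2\dl(F)$. The largest break of a compositum is the maximum of those of its factors. So $\dl(K')\le2\max_a\dl(K(a))$, which proves \eqref{aux}.

Apply the second formula in \eqref{hilb} to $K'K_{i+\ell}/K'K_{i-1}$ and to $K'K_{i+\ell}/K'K_i$, and subtract. The embeddings $\sigma$ that remain send $x=\alpha_{i+\ell}$ to distinct points of $X(i,\ell)$. They fix $A$ pointwise, so \eqref{move} with $\varphi=(x-a)/(x-a')$ gives $u(\sigma\pi/\pi-1)\le\lambda_A(x,\sigma x)$. Hence
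\[ \dl(K'K_i)-\dl(K'K_{i-1})\le\sum_{y\in X(i,\ell)}\lambda_A(\alpha_{i+\ell},y). \]
We also have $\delta_n\le1+\dl(K'K_n)$ and $\dl(K'K_{n_0})\le\delta(K')+\delta_{n_0}$. Summing over $n_0<i\le n$ and using \eqref{small} and \eqref{aux}, we obtain
\[ \int_S\delta_n\le\#S+C\ell^2+r_{n_0}+o(s)=o(s). \]
With \eqref{goodsmall}, this shows that $r_n=o(\log D_n)$. The contradiction proves \eqref{goal} and completes the proof of Theorem \ref{main}. \qed

\section{Applications}\label{apps}

The deduction of Theorem \ref{sook} follows Sookdeo's argument for number fields; see \cite{Soo} and \cite[Section 3.1]{JL}. A point $x\in\bP^1(\Kbar)$ is $S$-integral relative to $\gamma$ if $\lambda(x,\gamma)=0$ at every place of $\Kbar$ outside $S$.

\begin{proof}[Proof of Theorem \ref{sook}]
The iterated inverse images of a periodic point consist of a cycle and the iterated inverse images of finitely many non-periodic points. So after extending $K$ we may assume that $\beta$ is not periodic. Enlarge $S$ to contain the places of bad reduction. As in Section \ref{red}, there is an $N$ such that every $\alpha\in f^{-N}(\beta)$ is stable.

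If one point of $f^{-m}(\alpha)$ is $S$-integral relative to $\gamma$, then all are, since they are conjugate. By \eqref{pull}, $f^m(\gamma)$ is then $S$-integral relative to $\alpha$. Now $f$ is not isotrivial and $\alpha$ is not exceptional. By \cite[Theorem 1.4]{CHT}, applied over $K(\alpha)$, the forward orbit of $\gamma$ contains only finitely many such points. As $\gamma$ is wandering, $m$ is bounded.
\end{proof}

In the next proof, non-primitive places are excluded by the device used in \cite{GNT}.

\begin{proof}[Proof of Theorem \ref{index}]
The map $f$ is separable, since it is quadratic and has a critical point. The reductions in Sections \ref{prelim} and \ref{pairs} can only shrink the Galois group, and they do not require replacing $\beta$. It suffices to show that for all large $n$, the Galois group of $K(f^{-n}(\beta))$ contains every transposition of two points of $f^{-n}(\beta)$ with the same image under $f$. By Theorem \ref{main}, the backward orbits of $\beta$ fall into finitely many Galois orbits. So it is enough to fix one, and to produce the transposition of $f^{-1}(\alpha_{n-1})$ for all large $n$.

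Let $c$ be the wandering critical point, and take $b$ from Lemma \ref{regular} with $\epsilon=\hh(c)/2$. Fix a $(b,b)$-generic $j$ larger than every deficient integer. Let $\Sigma_n$ consist of $S$ and the places at which one of the following holds:
\begin{itemize}
\item $\beta$ is congruent to $f^i(c')$ for a preperiodic critical point $c'$ and some $i\geq1$;
\item $f^i(c)\equiv\beta$ or $f^i(\beta)\equiv\beta$ for some $1\le i\le n/2$.
\end{itemize}
Since $\beta$ is neither post-critical nor periodic, $\#\Sigma_n=O(2^{n/2})$. By Lemma \ref{regular}(ii), for large $n$ there is a regular place $u$ outside $\Sigma_n$ with $\alpha_j\equiv f^{n-j}(c)$. After replacing $u$ by a conjugate over $K_j$, we have $\alpha_n\equiv c$. By Lemma \ref{regular}(i), $u$ ramifies in $K_n$.

At $u$ we have $f^n(c)\equiv\beta$. If also $f^i(c)\equiv\beta$ with $0<i<n$, then $f^{n-i}(\beta)\equiv\beta$. One of $i$ and $n-i$ is at most $n/2$, so this is excluded. Hence the reduction of $f^{-n}(\beta)$ has exactly one multiple point, namely the common reduction of the two points of $f^{-1}(\alpha_{n-1})$. The inertia group at $u$ preserves reductions and acts nontrivially, so it acts by the required transposition.
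\end{proof}

Our proof uses a wandering critical point throughout, and says nothing about post-critically finite maps. In the counterexample in the introduction, $\beta$ is preperiodic. This leaves the following question.

\begin{question}
Let $f$ be a non-isotrivial post-critically finite rational function over a function field of characteristic $p$. Is $(f,\beta)$ eventually stable for every wandering point $\beta$?
\end{question}

\begin{thebibliography}{BDGHT}

\bibitem[Bak]{Bak} M. Baker, \emph{A finiteness theorem for canonical heights attached to rational maps over function fields}, J. Reine Angew. Math. \textbf{626} (2009).

\bibitem[BDGHT]{BDGHT} A. Bridy, J. R. Doyle, D. Ghioca, L.-C. Hsia, and T. J. Tucker, \emph{Finite index theorems for iterated Galois groups of unicritical polynomials}, Trans. Amer. Math. Soc. \textbf{374} (2021).

\bibitem[CHT]{CHT} A. Carney, W. Hindes, and T. J. Tucker, \emph{Integral points in orbits in characteristic $p$}, arXiv:2108.03123.

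\bibitem[CLT]{CLT} A. Chambert-Loir and A. Thuillier, \emph{Mesures de Mahler et \'equidistribution logarithmique}, Ann. Inst. Fourier \textbf{59} (2009).

\bibitem[Del]{Del} P. Deligne, \emph{Les corps locaux de caract\'eristique $p$, limites de corps locaux de caract\'eristique $0$}, Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984.

\bibitem[GNT]{GNT} C. Gratton, K. Nguyen, and T. J. Tucker, \emph{$ABC$ implies primitive prime divisors in arithmetic dynamics}, Bull. Lond. Math. Soc. \textbf{45} (2013).

\bibitem[Gub]{Gub} W. Gubler, \emph{Equidistribution over function fields}, Manuscripta Math. \textbf{127} (2008).

\bibitem[Hab]{Hab} P. Habegger, \emph{Quasi-equivalence of heights and Runge's theorem}, Number Theory -- Diophantine Problems, Uniform Distribution and Applications, Springer, 2017.

\bibitem[HJM]{HJM} S. Hamblen, R. Jones, and K. Madhu, \emph{The density of primes in orbits of $z^d+c$}, Int. Math. Res. Not. (2015).

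\bibitem[HJ]{HJ} W. Hindes and R. Jones, \emph{Riccati equations and polynomial dynamics over function fields}, Trans. Amer. Math. Soc. \textbf{373} (2020).

\bibitem[JX]{JX} Z. Ji and J. Xie, \emph{Genus and gonality of small curves, dynamical uniform boundedness, and bifurcation}, arXiv:2607.12561.

\bibitem[JL]{JL} R. Jones and A. Levy, \emph{Eventually stable rational functions}, Int. J. Number Theory \textbf{13} (2017).

\bibitem[Kim]{Kim} M. Kim, \emph{Geometric height inequalities and the Kodaira--Spencer map}, Compositio Math. \textbf{105} (1997).

\bibitem[Osg]{Osg} C. F. Osgood, \emph{Sometimes effective Thue--Siegel--Roth--Schmidt--Nevanlinna bounds, or better}, J. Number Theory \textbf{21} (1985).

\bibitem[Ser]{Ser} J.-P. Serre, \emph{Local Fields}, Springer, 1979.

\bibitem[Sil]{Sil} J. H. Silverman, \emph{The space of rational maps on $\bP^1$}, Duke Math. J. \textbf{94} (1998).

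\bibitem[Soo]{Soo} V. A. Sookdeo, \emph{Integer points in backward orbits}, J. Number Theory \textbf{131} (2011).

\bibitem[TZ]{TZ} T. J. Tucker and Z. Zhu, \emph{A counterexample to the eventual stability conjecture}, arXiv:2610.28688.

\bibitem[Voj]{Voj} P. Vojta, \emph{On algebraic points on curves}, Compositio Math. \textbf{78} (1991).

\end{thebibliography}

\end{document}
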